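\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bh}{\mathbf{h}}

\title{Sharp $L^p$ bounds for eigenfunctions on compact simple Lie groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a compact simple Lie group of dimension $d$ and sufficiently large rank $r$. For every $p\ge 2$ we determine the optimal growth exponent of the $L^p$ norms of Laplace eigenfunctions on $G$. The exponent has two branches, which meet at $p_0=2(d+r)/(d+r-4)$, and above $p_0$ the estimate holds with no loss. This is the analogue for $G$ of the discrete restriction conjecture for flat tori. The main step transfers decoupling from a maximal torus to the group, by evaluating complexified matrix elements on Grauert tubes of variable radius.
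\end{abstract}

\section{Introduction}

Let $G$ be a compact connected Lie group with simple Lie algebra $\mathfrak g$, endowed with a biinvariant metric and with its Haar probability measure. Let $d$ be its dimension, $r$ its rank, and $n=(d-r)/2$ the number of positive roots. Fix a maximal torus $T$ with Lie algebra $\ft$, weight lattice $\Lambda$ and Weyl group $W$, and let $\rho$ be the half-sum of the positive roots. Functions on $G$ lift to its universal cover. We therefore take $G$ simply connected, except in \S\ref{sec:example}, which applies to any $G$.

We label an irreducible representation by its highest weight plus $\rho$, so that the labels form the set $\Lambda^{++}$ of strictly dominant weights. Let $E_\mu$ be the orthogonal projector of $L^2(G)$ onto the span of the matrix elements of the representation $\mu$. The positive Laplacian $\Delta$ acts on this span as $|\mu|^2-|\rho|^2$. Hence the projector onto the eigenspace with eigenvalue $\lambda^2$ is
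\begin{equation}\label{eq:P}
P=\sum_{\mu\in S}E_\mu,\qquad S:=\{\mu\in\Lambda^{++}:|\mu|=N\},\qquad N^2:=\lambda^2+|\rho|^2 .
\end{equation}

Matrix elements extend holomorphically to the complexification $\tilde G$, which is exhausted by the Grauert tubes of $G$. Gallivanone and Paoletti \cite{gp} describe how these extensions concentrate on a fixed tube boundary as the weight goes to infinity along a ray. They deduce $L^\infty$ and $L^p\to L^q$ estimates, in the line of those of Zelditch \cite{ze} and of Chang and Rabinowitz \cite{cr} for general Grauert tubes. The model for the $L^p$ estimates is Sogge's theorem \cite{so} in the real domain. It says that on any compact $d$-manifold an eigenfunction with eigenvalue $\lambda^2\ge1$ satisfies
\begin{equation}\label{eq:sogge}
\|\varphi\|_p\le C\,\lambda^{\max\{\frac{d-1}{2}\sigma,\ d\sigma-\frac12\}}\,\|\varphi\|_2,
\qquad \sigma:=\frac12-\frac1p,\quad 2\le p\le\infty .
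\end{equation}

The results of \cite{gp} concern one representation at a time. So do the higher rank versions of \eqref{eq:sogge} for joint eigenfunctions, due to Marshall \cite{ma} (see \cite{hhh} for recent sharp bounds in the noncompact type). An eigenspace of $\Delta$, however, typically contains about $\lambda^{r-2}$ different representations, and to find the true form of \eqref{eq:sogge} on $G$ one has to understand how they interfere.

For the standard torus of dimension $d\ge3$, this problem is Bourgain's discrete restriction conjecture \cite{b1}, which predicts the exponent $\max\{0,d\sigma-1\}+\epsilon$. Bourgain and Demeter \cite{bd} proved it for $\sigma\le 1/(d+1)$ and, when $d\ge4$, for $\sigma\ge1/(d-1)$. For compact semisimple groups of rank at least five, Y.~Zhang \cite{zh} obtained the exponent $d\sigma-1$ by the circle method, in a range of $p$ that stops short of the optimal one. Huang, Sogge and Taylor \cite{hst} treated products of spheres for large $p$.

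We solve the problem, for all $p$, for all but finitely many compact simple Lie groups.

\begin{thm}\label{thm:main}
Suppose that $r\ge10^4$, and set
$$p_0:=\frac{2(d+r)}{d+r-4}.$$
Let $\Delta\varphi=\lambda^2\varphi$ with $\lambda\ge1$.
\begin{enumerate}
\item If $p_0<p\le\infty$, then
$$\|\varphi\|_p\le C_{G,p}\;\lambda^{\frac{d-2}{2}-\frac dp}\,\|\varphi\|_2 .$$
\item If $2\le p\le p_0$, then for every $\epsilon>0$
$$\|\varphi\|_p\le C_{G,\epsilon}\;\lambda^{\frac{d-r}{2}\left(\frac12-\frac1p\right)+\epsilon}\,\|\varphi\|_2 .$$
\end{enumerate}
Both exponents are optimal, apart from the $\epsilon$.
\end{thm}

Thus the growth exponent is $\max\{\frac{d-r}2\sigma,\,d\sigma-1\}$. It is smaller than Sogge's for every $p>2$, and formally it becomes Bourgain's when $r=d$. Since $p_0>2d/(d-2)$, the range in which the exponent $d\sigma-1$ is expected on a torus is not the correct one on $G$. No assumption is made on the position of the weights in the Weyl chamber.

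Theorem \ref{thm:main} follows from two statements about $P$, in both of which $r\ge10^4$. The first controls the largest values of an eigenfunction.

\begin{thm}\label{thm:split}
For every $K\in[1,N]$ one can write $P=P'+P''$ with
$$
\|P'\|_{L^2\to L^2}\le C\log^n(2K)\Big(\frac K{N^2}+\frac{K^3}{N^3}\Big),\qquad
\|P''\|_{L^1\to L^\infty}\le C\,N^{d-2}K^{28r-n}.
$$
\end{thm}

The second deals with values slightly above $N^{n/2}$, which is the height of a normalized highest weight matrix element.

\begin{thm}\label{thm:small}
Let $\epsilon>0$ and $N^\epsilon\le Q\le N^{1/40}$. If $E\subset G$ has measure $|E|\le N^{-n}Q^{-3n/2}$, then
$$\|1_E\,P\,1_E\|_{L^2\to L^2}\le C_{G,\epsilon}\,N^\epsilon\,Q^{-3}.$$
\end{thm}

Both proofs cut an exponential sum on $T$ into pieces. The pieces that lie near many walls are small on $L^2$, by a count of lattice points. In Theorem \ref{thm:split} the remaining pieces are bounded pointwise. In Theorem \ref{thm:small} this would lose a power of the cardinality of $S$. We evaluate instead the complexified components $E_\mu f$ on an orbit $G\exp(-iY)\,G\subset\tilde G$. Such orbits are the loci $X^\tau_{\mathcal O}$ of \cite{gp}. The evaluation turns a function on $G$ into a family of functions on $T$, to which the theorem of Bourgain and Demeter applies. Here the radius of the tube has to be allowed to shrink, and the weights to approach the walls.

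Several ingredients are borrowed. The transform is a wave packet transform in the sense of \cite{cf}, and its Plancherel theorem is Lassalle's Gutzmer formula \cite{la}. The passage from a splitting of $P$ to level sets is Bourgain's form of the Stein--Tomas argument \cite{b2}. Subdividing $T$ by the distances to the walls is central in \cite{zh}. Lemma \ref{lem:count} is an anisotropic version of the bounds of Bourgain and Rudnick \cite{br} for lattice points in spherical caps.

\subsection{Applications}

We keep the assumption $r\ge10^4$. The first application extends the upper branch of \eqref{eq:sogge} to all spectral windows, down to the spacing of the eigenvalues. Let $P_{\lambda,\delta}$ be the spectral projector of $\sqrt\Delta$ for $[\lambda,\lambda+\delta]$.

\begin{thm}\label{thm:window}
If $p>p_0$, $\lambda\ge1$ and $1/\lambda\le\delta\le1$, then
$$\|P_{\lambda,\delta}\|_{L^2\to L^p}\le C_{G,p}\,\lambda^{\frac{d-1}2-\frac dp}\,\delta^{\frac12}.$$
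\end{thm}

The second concerns exponents below $2$. On a general manifold, Sogge and Zelditch \cite{sz} proved that $\|\varphi\|_1\ge c\,\lambda^{-(d-1)/4}\|\varphi\|_2$.

\begin{thm}\label{thm:lower}
If $1\le q\le2$ and $\epsilon>0$, every eigenfunction with $\lambda\ge1$ satisfies
$$\|\varphi\|_q\ge c_{G,\epsilon}\,\lambda^{-\frac{d-r}2\left(\frac1q-\frac12\right)-\epsilon}\,\|\varphi\|_2 .$$
The exponent is optimal, apart from the $\epsilon$.
\end{thm}

We end with a remark on the hypothesis. The number $10^4$ has not been optimized, but large rank is used in an essential way. Decoupling on $T$ holds up to $\sigma=1/(r+1)$, far beyond the critical value $\sigma=2/(d+r)$, and the proof spends this margin. It does not settle the groups of small rank, nor Bourgain's conjecture itself.

\section{Notation}

\begin{enumerate}
\item The metric is scaled so that $|\alpha|^2\in\mathbb Z$ for all roots, and $\ft$ is identified with its dual. From now on, \emph{root} means positive root. The simple roots are $\alpha_i$, the fundamental weights are $\omega_i$, and $\mu_i:=\langle\mu,\alpha_i^\vee\rangle$.

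\item Points of $T$ are written additively, as elements of $\ft$ modulo a lattice. We set $e_\mu(t):=e^{i\langle\mu,t\rangle}$ and $|t|_\alpha:=|e_\alpha(t)-1|$. The Fourier coefficients of a function $k$ on $T$ are $\hat k(\mu)$, and $\|k\|_A:=\sum|\hat k(\mu)|$.

\item $\pi(\mu):=\prod_\alpha\langle\mu,\alpha\rangle/\langle\rho,\alpha\rangle$ and $A_\mu:=\sum_{w\in W}\det(w)\,e_{w\mu}$. The representation $\mu\in\Lambda^{++}$ has dimension $\pi(\mu)$ and character $\chi_\mu=A_\mu/A_\rho$. One has $|A_\rho(t)|=\prod_\alpha|t|_\alpha$.

\item For $g\in G$ and $\xi\in\mathfrak g$ we write $g\xi$ for $\Ad_g\xi$. For $Z\in\ft$, the element $\exp(-iZ)\in\tilde G$ acts on a vector of weight $\nu$ by $e^{\langle\nu,Z\rangle}$.

\item Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $G$, $p$ and $\epsilon$. We always assume that $N$ is large. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$, uniformly in the other variables.

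\item Since $r\ge10^4$, the root system is classical. Thus $r(r+1)/2\le n\le r^2$, and every root fails to be orthogonal to at most $4r$ roots. An \emph{octet} is a set of eight mutually orthogonal roots. By considering a maximal orthogonal subset, one sees that
\begin{equation}\label{eq:octet}
\text{a set of roots containing no octet has at most $28r$ elements.}
\end{equation}
\end{enumerate}

\section{An example}\label{sec:example}

Two families of eigenfunctions show that the exponents are optimal.

Let $v$ be a unit highest weight vector in a representation of $G$ with regular highest weight, and set $\varphi_k(g):=\langle gv,v\rangle^k$. This is a matrix element of the $k$-th representation on the corresponding ray, hence an eigenfunction with $\lambda\asymp k$. The function $|\langle gv,v\rangle|$ attains its maximum $1$ exactly on $T$, and is nondegenerate in the $2n$ normal directions. Therefore $\|\varphi_k\|_p\asymp k^{-n/p}$, and
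\begin{equation}\label{eq:beam}
\|\varphi_k\|_p/\|\varphi_k\|_2\asymp\lambda^{\frac{d-r}2\left(\frac12-\frac1p\right)}\qquad(1\le p\le\infty).
\end{equation}

The eigenvalues of $\Delta$ lie in a fixed discrete subgroup of $\mathbb R$. By Weyl's law and the pigeonhole principle, there are arbitrarily large $\lambda$ whose eigenspace has dimension $D\gtrsim\lambda^{d-2}$. The reproducing kernel $\varphi$ of this space at the identity has $\varphi(e)=D$ and $\|\varphi\|_2=D^{1/2}$. Bernstein's inequality $\|\varphi\|_\infty\lesssim\lambda^{d/p}\|\varphi\|_p$ then gives
\begin{equation}\label{eq:zonal}
\|\varphi\|_p/\|\varphi\|_2\gtrsim\lambda^{\frac{d-2}2-\frac dp}.
\end{equation}
The exponents in \eqref{eq:beam} and \eqref{eq:zonal} agree at $p=p_0$.

\section{Preliminaries}

\subsection{Central multipliers}

For $k\in C^\infty(T)$, define
$$\Op(k):=\sum_{\mu\in\Lambda^{++}}\Big(\sum_{w\in W}\hat k(w\mu)\Big)E_\mu .$$
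Thus $P=\Op(\sum_{\mu\in S}e_\mu)$. For any $\psi\in C^\infty(T)$,
\begin{equation}\label{eq:L2}
\|\Op(\psi k)\|_{L^2\to L^2}\le|W|\,\|\psi\|_A\,\sup|\hat k| .
\end{equation}
The operator $\Op(k)$ is convolution with a class function $\mathcal K$. By the Weyl character formula,
\begin{equation}\label{eq:kernel}
A_\rho(t)\,\mathcal K(t)=\sum_{w\in W}\det(w)\,\big(\pi(D)k\big)(wt)\qquad(t\in T),
\end{equation}
where $\pi(D)$ is the differential operator such that $\pi(D)e_\mu=\pi(\mu)e_\mu$.

\subsection{Lattice points on spheres}

\begin{lem}\label{lem:count}
Let $S'\subset S$, let $\{\beta_1,\dots,\beta_8\}$ be an octet, and let $R_i,b_i\ge1$ satisfy $|\langle\mu,\beta_i^\vee\rangle|+R_i\gtrsim b_i$ for all $\mu\in S'$. Then, for every $\nu\in\Lambda$,
$$
\#\Big\{x\in\mathbb Z^8:\ |x_i|\le R_i,\ \nu+\sum_i x_i\beta_i\in S'\Big\}\lesssim
\prod_{i=1}^8R_i\Big(\frac1{R_i^3}+\frac1{R_ib_i}\Big)^{1/8}.
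$$
\end{lem}

\begin{proof}
After doubling the $R_i$ we may assume that $\nu\in S'$. With $B_i:=\langle\nu,\beta_i^\vee\rangle\in\mathbb Z$, the points counted satisfy $\sum|\beta_i|^2(x_i^2+B_ix_i)=0$. Set $F_i(s):=\sum_{|x|\le R_i}e^{2\pi is(x^2+B_ix)}$. By H\"older's inequality, their number is at most
$$\int_0^1\prod_iF_i(|\beta_i|^2s)\,ds\le\prod_i\|F_i\|_{L^8[0,1]}.$$
Drop the index $i$. Then $\|F\|_8^8$ counts the solutions in $[-R,R]^8\cap\mathbb Z^8$ of $\Sigma_2+B\,\Sigma_1=0$, where $\Sigma_m=\sum_{u=1}^4(x_u^m-x_{u+4}^m)$. The equation allows $O(1+R^2/(|B|+R))$ values of $\Sigma_1$, and each of them determines $\Sigma_2$. The number of solutions with prescribed $(\Sigma_1,\Sigma_2)$ is at most
$$\int_{[0,1]^2}\Big|\sum_{|x|\le R}e^{2\pi i(sx^2+s'x)}\Big|^8ds\,ds'\lesssim R^5,$$
by the classical quadratic mean value estimate (see e.g.\ \cite{b2}). Hence $\|F\|_8^8\lesssim R^5+R^7/b$.
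\end{proof}

The set $S$ meets $O(N^{r-8})$ cosets of $\sum\mathbb Z\beta_i$. Taking $R_i\asymp b_i\asymp N$, we recover the familiar bound
\begin{equation}\label{eq:cardS}
\#S\lesssim N^{r-2}.
\end{equation}

\subsection{Decoupling}

Set $p_1:=2(r+1)/(r-1)$, and let $p_1'$ be the conjugate exponent. We use the following theorem of Bourgain and Demeter \cite[\S2]{bd}, which holds for any lattice. If the frequencies of a function $F$ on $T$ lie in $\{\mu\in\Lambda:|\mu|=N\}$, then $\|F\|_{p_1}\lesssim N^\epsilon\|F\|_2$ for every $\epsilon>0$.

Let $S'\subset S$ and $\kappa=\sum_{\mu\in S'}e_\mu$. By duality, convolution with $\kappa$ maps $L^{p_1'}(T)$ to $L^{p_1}(T)$ with norm $O(N^\epsilon)$. Multiplying $\kappa$ by a character does not change this norm, so
\begin{equation}\label{eq:dec}
\|(\psi\kappa)*F\|_{p_1}\lesssim N^\epsilon\,\|\psi\|_A\,\|F\|_{p_1'} .
\end{equation}

\subsection{The Gutzmer formula}

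Let $y=\exp(-iY)$ with $Y\in\ft$. The holomorphic extension of $E_\mu f$, which we denote by the same symbol, satisfies
\begin{equation}\label{eq:ext}
E_\mu f(ayb^{-1})=\pi(\mu)\int_Gf(x)\,\chi_\mu(b^{-1}x^{-1}a\,y)\,dx\qquad(a,b\in G).
\end{equation}
Schur orthogonality gives $\int_G\chi_\mu(gy)\overline{\chi_\nu(gy)}\,dg=\delta_{\mu\nu}\,\chi_\mu(y^2)/\pi(\mu)$, and likewise
\begin{equation}\label{eq:gutz}
\int_{G\times G}E_\mu f(ayb^{-1})\,\overline{E_\nu f'(ayb^{-1})}\,da\,db=\delta_{\mu\nu}\,\frac{\chi_\mu(y^2)}{\pi(\mu)}\,\langle E_\mu f,f'\rangle .
\end{equation}

\section{Proofs of the Theorems}

\subsection{Proof of Theorem \ref{thm:split}}

\begin{proof}
Set $M:=NK^{-1/2}$. Divide $S$ into $O(\log^n(2K))$ classes $S'$, on each of which
$$N_\alpha\le\max\{M,\langle\mu,\alpha^\vee\rangle\}<2N_\alpha\quad\text{for all roots }\alpha,$$
with fixed numbers $N_\alpha\in\{M,2M,4M,\dots\}$. Fix a class, and put $\kappa:=\sum_{\mu\in S'}e_\mu$ and $R_\alpha:=\lceil M^2/N_\alpha\rceil$. Then
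$$N/K\lesssim R_\alpha\lesssim M,\qquad R_\alpha N_\alpha\asymp M^2,\qquad\langle\mu,\alpha^\vee\rangle+R_\alpha\ge N_\alpha\quad(\mu\in S').$$
With $\mathcal A$ ranging over all octets, define
$$
F_\alpha:=\frac1{2R_\alpha+1}\sum_{|x|\le R_\alpha}e_{x\alpha},\qquad
F_{\mathcal A}:=\prod_{\alpha\in\mathcal A}F_\alpha,\qquad
\psi:=\prod_{\mathcal A}(1-F_{\mathcal A})^{2n}.
$$
Let $P'$ and $P''$ be the sums over the classes of $\Op((1-\psi)\kappa)$ and $\Op(\psi\kappa)$, respectively.

Expanding the product, we find $1-\psi=\sum_{\mathcal A}u_{\mathcal A}F_{\mathcal A}$ with $\|u_{\mathcal A}\|_A\lesssim1$. By Lemma \ref{lem:count} with $b_\alpha=N_\alpha$, the Fourier coefficients of $F_{\mathcal A}\kappa$ are $O(K^3/N^3+K/N^2)$. The bound for $P'$ follows from \eqref{eq:L2}.

To bound $P''$, set
$$\varsigma(t):=\min\Big\{1,\ \min_{\mathcal A}\max_{\alpha\in\mathcal A}R_\alpha|t|_\alpha\Big\}.$$
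We have $|1-F_{\mathcal A}(t)|\lesssim\max_{\alpha\in\mathcal A}R_\alpha|t|_\alpha$, and each derivative of $F_{\mathcal A}$ costs a factor $O(M)$. Hence the derivatives of $\psi$ of order $u\le n$ are $O(M^u\varsigma^n)$. As $M\le N_\alpha$, it follows that
$$|\pi(D)(\psi\kappa)(t)|\lesssim\#S'\cdot\varsigma(t)^n\prod_\alpha N_\alpha .$$

Suppose that $|t|_\alpha\ge c/N$ for all $\alpha$, where $c>0$ is a small constant. The roots with $R_\alpha|t|_\alpha<\varsigma(t)$ contain no octet, so there are at most $28r$ of them. For these we use $N_\alpha/|t|_\alpha\lesssim N^2=M^2K$. For the others, $N_\alpha/|t|_\alpha\lesssim M^2/\varsigma(t)$. The condition on $t$ is $W$-invariant, so \eqref{eq:kernel} shows that the kernel $\mathcal K$ of $\Op(\psi\kappa)$ satisfies
$$|\mathcal K(t)|\lesssim\#S'\cdot M^{2n}K^{28r}=\#S'\cdot N^{2n}K^{28r-n}$$
at all such points.

Every point of $T$ lies within $O(c/N)$ of such a point, and $\mathcal K|_T$ is a trigonometric polynomial of degree $O(N)$. If $c$ is small enough, Bernstein's inequality for the gradient extends the bound to all of $T$. It remains to sum over the classes and use \eqref{eq:cardS}.
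\end{proof}

\subsection{Proof of Theorem \ref{thm:small}}

Throughout this section we write
$$\Xi:=Q^{1/r},\qquad\tau_0:=Q^{-3}\,\Xi^{-2}.$$
Since $Q\ge N^\epsilon$, a quantity that is $O(N^C\Xi^{-A})$ for every $A$, with $C$ fixed, is negligible.

\subsubsection{Decomposing the projector}\label{sec:decomp}

Let $B$ be a large constant depending on $G$. For each $\mu\in S$, one of the $r+1$ intervals $(B^uQ^{15},B^{u+1}Q^{15}]$, $0\le u\le r$, contains none of the $\mu_i$. We can therefore divide $S$ into $O(\log^rN)$ classes $S'$ of the following form. Each class comes with a number $M\asymp Q^{15}$, $M\ge Q^{15}$, a partition of the indices $i$ into \emph{low} and \emph{high}, and numbers $N_i$, such that for $\mu\in S'$
$$\mu_i\le N_i=M\quad(i\text{ low}),\qquad BM\le N_i\le\mu_i<2N_i\quad(i\text{ high}).$$
Since $Q\le N^{1/40}$, at least one index is high.

Fix a class, and set $\kappa:=\sum_{\mu\in S'}e_\mu$. Let $\fz$ be the span of the $\omega_i$ with $i$ high, and let $L\subset G$ be its centralizer. Denote by $\mathfrak l$, $W_L$ and $R_L$ the Lie algebra, Weyl group and set of roots of $L$. Let $j$ be the number of low indices, and set $n_L:=\#R_L\ge j$. For a root $\alpha$, let $N_\alpha$ be the largest $N_i$ such that $\alpha_i$ occurs in $\alpha$.

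Let $h_0$ be the largest power of $2$ not exceeding $Q^{-3}$. Choose a standard smooth dyadic partition of unity $1=\sum\psi_h$ on the unit circle, with $h=1,\frac12,\dots,h_0$. Here $\psi_h$ is supported in $\{h/2\le|z-1|\le2h\}$ if $h>h_0$, and in $\{|z-1|\le2h_0\}$ if $h=h_0$. The $x$-th Fourier coefficient of $\psi_h$ is $O(h(1+h|x|)^{-A})$ for every $A$. For a family $\bh=(h_\alpha)$, put
$$\psi_{\bh}:=\prod_\alpha\psi_{h_\alpha}\circ e_\alpha .$$
Then $P$ is a sum of $O(\log^{r+n}N)$ operators $\Op(\psi_{\bh}\kappa)$, and it suffices to prove that for each of them
\begin{equation}\label{eq:goal}
\|1_E\,\Op(\psi_{\bh}\kappa)\,1_E\|_{L^2\to L^2}\lesssim Q^{-3}.
\end{equation}

There are two cases in which \eqref{eq:goal} follows at once from \eqref{eq:L2}.
\begin{itemize}
\item Suppose that $h_\alpha=h_0$ for some $\alpha$. A line meets a sphere in at most two points, so the Fourier coefficients of $(\psi_{h_0}\circ e_\alpha)\,\kappa$ are $O(Q^{-3})$.
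\item Suppose that $h_\alpha\le1/Q$ for all $\alpha$ in an octet $\mathcal A$ disjoint from $R_L$. Apply Lemma \ref{lem:count} with $R_\alpha=1/h_\alpha$ and $b_\alpha=M$, and sum over translates of the box. This shows that the Fourier coefficients of $\kappa\prod_{\alpha\in\mathcal A}\psi_{h_\alpha}\circ e_\alpha$ are $O(Q^{-3})$.
\end{itemize}
From now on we exclude these cases. By \eqref{eq:octet},
\begin{equation}\label{eq:good}
h_\alpha>Q^{-3}\ \text{ for all }\alpha,\qquad\#\{\alpha:h_\alpha\le1/Q\}\le28r+n_L .
\end{equation}
Moreover, $|t|_\alpha\ge h_\alpha/2$ on the support of $\psi_{\bh}$.

\subsubsection{Complexified wave packets}

Fix $\tau\in\{1,1/Q\}$, to be chosen later. Define $Y\in\fz$ by $\langle\alpha_i,Y\rangle=\tau$ for $i$ high, and set $y:=\exp(-iY)$. This element commutes with $L$. Put $\tilde N_i:=N_i$ for $i$ high and $\tilde N_i:=1/\tau_0$ for $i$ low.

Call a smooth function $\beta:\ft\to\mathbb R$ \emph{admissible} if it is $W_L$-invariant, is supported in
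$$\mathcal C:=\big\{|\mu_i|\le B^{1/2}M\ (i\text{ low}),\quad N_i/4\le\mu_i\le8N_i\ (i\text{ high})\big\},$$
and satisfies $|\partial^u\beta|\le C_u\prod_i\tilde N_i^{-u_i}$ in the coordinates $\mu_i$, for every multi-index $u$. If $B$ is large, then $\langle\mu,\alpha\rangle\asymp N_\alpha$ on $\mathcal C$ for all $\alpha\notin R_L$.

There is an admissible $\beta_0$ that equals $1$ on the $Q^4$-neighbourhood of $S'$. To obtain one, take a product of cutoffs in the variables $\mu_i$ adapted to $\mathcal C$, and multiply together its $W_L$-translates. The derivative bounds hold because $W_L$ fixes $\omega_i$ for $i$ high.

We shall use the following inequality. Let $Z$ and $\mu\in\mathcal C$ be dominant, with $|Z-Y|\le c\tau$ and $c$ small. Then
\begin{equation}\label{eq:gap}
\langle\mu-w\mu,Z\rangle\gtrsim\tau M\ge Q^{14}\qquad(w\notin W_L).
\end{equation}
Indeed, $Z-w^{-1}Z$ is a nonnegative combination of simple roots. The sum of the coefficients of the high ones is $\langle Z-w^{-1}Z,Y\rangle/\tau$, which is $\gtrsim\tau$ because $w^{-1}Y\ne Y$.

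Define on $\mathcal C$ the $W_L$-invariant functions
$$
\gamma(\mu):=e^{-\langle\mu,Y\rangle}\prod_{\alpha\notin R_L}\Big(2\sinh\langle\alpha,Y\rangle\,\frac{\langle\mu,\alpha\rangle}{\langle\rho,\alpha\rangle}\Big)^{1/2},
\qquad
c_\mu(t):=\sum_{w\in W_L}e^{-i\langle w\mu,t\rangle}.
$$
In the Weyl character formula at $y^2$, the terms with $w\notin W_L$ are negligible relative to the others, by \eqref{eq:gap}. Hence
\begin{equation}\label{eq:norm}
\gamma(\mu)^2\,\chi_\mu(y^2)/\pi(\mu)=1+\text{negligible}\qquad(\mu\in\mathcal C\cap\Lambda^{++}).
\end{equation}

For admissible $\beta$, and for $a,b,g\in G$ and $t\in T$, set
\begin{align*}
\mathcal W_\beta f(a,b;t)&:=\sum_{\mu\in\Lambda^{++}}\beta(\mu)\gamma(\mu)\,c_\mu(t)\,E_\mu f(ayb^{-1}),\\
\Psi^\beta_t(g)&:=\sum_{\mu\in\Lambda^{++}}\beta(\mu)\gamma(\mu)\,c_\mu(t)\,\pi(\mu)\,\chi_\mu(gy).
\end{align*}
By \eqref{eq:ext}, the integral kernel of $\mathcal W_\beta$ is $\Psi^\beta_t(b^{-1}x^{-1}a)$. By \eqref{eq:gutz} and \eqref{eq:norm}, for every $t$,
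\begin{equation}\label{eq:bessel}
\|\mathcal W_\beta f(\cdot,\cdot\,;t)\|_{L^2(G\times G)}\lesssim\|f\|_2,\qquad
\|\Psi^\beta_t\|_2^2\lesssim\prod_iN_i\prod_\alpha N_\alpha^2 .
\end{equation}

The next lemma locates $\Psi_t^\beta$. For $i$ high, set $\theta_i:=\Xi\,(\tau N_i)^{-1/2}$, and note that $\theta_i\le Q^{-6}$.

\begin{lem}\label{lem:packet}
Let $\beta$ be admissible and $g\in G$. Either $\Psi^\beta_t(g)$ is negligible for all $t$, or there exist $u,\hat u\in G$, $l\in L$ and $s\in T$ such that:
\begin{enumerate}
\item $g=u\exp(s)\,\hat u^{-1}$, and $u,\hat u$ lie within $O(Q^{-6})$ of $l$;
\item $|u\omega_i-\omega_i|\le\theta_i$ and $|\hat u\omega_i-u\omega_i|\lesssim\tau\theta_i$ for all high $i$;
\item $\Psi^\beta_t(g)$ is negligible unless there is $w\in W_L$ such that $|e_{\omega_i}(s-wt)-1|\lesssim\Xi/\tilde N_i$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U\subset\tilde G$ be the unipotent subgroup generated by the positive root spaces. By the Jordan and Iwasawa decompositions, there are $u\in G$, $s\in T$ and a dominant $Z\in\ft$ such that
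$$u^{-1}gy\,u\in\exp(s)\exp(-iZ)\,U.$$
Define $\hat u\in G$ by $g\hat u=u\exp(s)$. Then $yu\in\hat u\exp(-iZ)\,U$, and this is the Iwasawa decomposition of $yu$.

Let $v_i$ be a unit highest weight vector in the $i$-th fundamental representation. Then $e^{\langle\omega_i,Z\rangle}=\|y\,uv_i\|$, so $\langle\omega_i,Y-Z\rangle\ge0$ for all $i$. Every other weight of this representation lies below $\omega_i-\alpha_i$. Thus, for $i$ high,
$$\langle\omega_i,Y-Z\rangle\gtrsim\tau\big(1-|\langle uv_i,v_i\rangle|^2\big)\asymp\tau\,|u\omega_i-\omega_i|^2 .$$
Since $|\chi_\mu(gy)|\le\pi(\mu)\,e^{\langle\mu-\rho,Z\rangle}$, we conclude that $\Psi^\beta_t(g)$ is negligible unless $|u\omega_i-\omega_i|\le\theta_i$ for all high $i$. Assume that these inequalities hold.

Then $u=\exp(C)\,l$ with $l\in L$ and $|C|\lesssim Q^{-6}$, and so $yu=\exp(\Ad_yC)\,l\,y$. The Iwasawa decomposition is smooth, so $\hat u$ is within $O(Q^{-6})$ of $l$, and $Z=Y+O(Q^{-6})$. This proves 1.

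The orbit $G\omega_i$ is a flag manifold on which $\tilde G$ acts, and $y$ sends $u\omega_i$ to $\hat u\omega_i$. This action of $y$ fixes $\omega_i$ and differs from the identity by $O(\tau)$ in the $C^1$ norm. This proves 2.

To prove 3, put $\zeta:=Z+is$ and apply the Weyl character formula to $\chi_\mu(gy)$. By \eqref{eq:gap}, the terms with $w\notin W_L$ contribute negligibly. We unfold the others using $\pi(w\mu)=\det(w)\pi(\mu)$. Up to a negligible error, the product of $\Psi^\beta_t(g)$ with the Weyl denominator at $\zeta$ is then
$$
\sum_{w\in W_L}\ \sum_{\mu\in\Lambda}F(\mu)\,e^{\langle\mu,\ \zeta-Y-iwt\rangle},\qquad
F(\mu):=\beta(\mu)\gamma(\mu)e^{\langle\mu,Y\rangle}\pi(\mu).
$$
Every $\mu\in\operatorname{supp}\beta$ is $W_L$-conjugate to a dominant weight, so the exponentials have modulus at most $1$. Moreover $|\partial^uF|\lesssim N^{C}\prod_i\tilde N_i^{-u_i}$, with $C$ independent of $u$. Each summation by parts in $\mu_i$ gains a factor
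$$\big(\tilde N_i\,|e^{\langle\omega_i,\ \zeta-Y-iwt\rangle}-1|\big)^{-1}.$$
So the sum is negligible unless the condition in 3 holds.

It remains to divide by the Weyl denominator. The estimates just made are unaffected if $\zeta$ moves by $O(N^{-2})$, and $\Psi_t^\beta(g)$ is an entire function of $\zeta$. The complex line $\zeta+\mathbb C\rho$ contains a circle centred at $\zeta$, of radius $\asymp N^{-2}$, on which the denominator has modulus $\gtrsim N^{-2n}$. The maximum principle completes the proof.
\end{proof}

\subsubsection{From the torus to the group}

Consider the symmetric convex bodies
$$
\mathcal B:=\{t\in\ft:|\langle\alpha,t\rangle|\le h_\alpha\ \ \forall\alpha\},\qquad
\mathcal B_\tau:=\{t\in\ft:|\langle\alpha,t\rangle|\le\min(h_\alpha,\tau)\ \ \forall\alpha\}.
$$
Let $J_1:=\fz\cap c\,\mathcal B_\tau$ with $c>0$ a small constant, and let $J_2$ be the ball of radius $\tau_0$ in $\fz^\perp\subset\ft$. We regard
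$$J:=J_1+J_2,\qquad I:=\operatorname{supp}\psi_{\bh}+J$$
as subsets of $T$. By \eqref{eq:good} and the choice of $\tau_0$,
\begin{equation}\label{eq:sep}
|t-t_1|_\alpha\ge h_\alpha/4\qquad(t\in I,\ t_1\in J_1).
\end{equation}
Finally, set
$$
\mathfrak D:=Q^{15r}\,M^{2n_L}\,(N/\tau)^{n-n_L}\prod_\alpha\max(1,\tau/h_\alpha)^2 .
$$

\begin{lem}\label{lem:overlap}
If $\beta,\beta'$ are admissible, then for all $x,x'\in G$
$$
\int_{G\times G}\int_I\int_J\big|\Psi^\beta_t(b^{-1}x^{-1}a)\big|\,\big|\Psi^{\beta'}_{t'}(b^{-1}x'^{-1}a)\big|\,dt'\,dt\,da\,db\lesssim(|I|\,|J|)^{1/2}\,\mathfrak D .
$$
\end{lem}

\begin{proof}
Write $g=b^{-1}x^{-1}a$, $g'=b^{-1}x'^{-1}a$ and $z=x'x^{-1}$, so that $g'^{-1}g=a^{-1}za$. Translating $a$ on the left, we may assume that $z\in T$. We may discard the points where either factor is negligible. At any remaining point, Lemma \ref{lem:packet} provides data $(u,\hat u,l,s)$ for $g$ and $(u',\hat u',l',s')$ for $g'$. We first show that $a$ lies in a small set.

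\emph{Step 1: the element $z$ is regular.} Write $t'=t_1+t_2$ with $t_m\in J_m$. By parts 1 and 3 of Lemma \ref{lem:packet}, $g'$ is within $O(\Xi\tau_0)$ of $\exp(t_1)$, which is central in $L$. In particular, $g'$ is within $O(\tau)$ of the identity. Similarly, $g$ is within $O(\Xi\tau_0)$ of an $L$-conjugate of $\exp(t)$. Hence $z$ is within $O(Q^{-3}/\Xi)$ of a conjugate of $\exp(t-t_1)$.

Compare the singular values of $\Ad-1$ at these two elements, and use \eqref{eq:good} and \eqref{eq:sep}. We find that $m_\alpha:=\max(1,\tau/|z|_\alpha)$ satisfies
\begin{equation}\label{eq:m}
m_\alpha\lesssim Q^3,\qquad\prod_\alpha m_\alpha\lesssim\prod_\alpha\max(1,\tau/h_\alpha).
\end{equation}

\emph{Step 2: approximately fixed flags.} Let $i$ be high, and set $\xi:=\hat u\omega_i$ and $\xi':=\hat u'\omega_i$. Both lie within $O(\theta_i)$ of $\omega_i$. Since $g\xi=u\omega_i$ and $g'\xi'=u'\omega_i$, part 2 of Lemma \ref{lem:packet} gives
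$$
|g\xi-\xi|\lesssim\tau\theta_i,\qquad
|g'\xi-\xi|\le|(g'-1)(\xi-\xi')|+|g'\xi'-\xi'|\lesssim\tau\theta_i .
$$
Therefore $|z(a\xi)-a\xi|\lesssim\tau\theta_i$. The component of $a\xi$ in the real root plane of $\alpha$ is then $O(\tau\theta_i/|z|_\alpha)$. It follows that $a$ belongs to the set
$$\mathcal V:=\{a\in G:\ |(a\omega_i)_\alpha|\le C\,\theta_i\,m_\alpha\ \text{ for all high $i$ and all }\alpha\},$$
which depends only on $z$.

\emph{Step 3: the measure of $\mathcal V$.} Let $\xi_0:=\sum_{i\text{ high}}\omega_i$, whose stabilizer is $L$. The projection of the orbit $G\xi_0$ to $\ft^\perp$ vanishes exactly on $W\xi_0$, and is an immersion there. For $a\in\mathcal V$, the projection of $a\xi_0$ is $O(Q^{-3})$. So $a\in w\exp(X)L$, where $w$ is one of a fixed set of representatives of $W$, and $X\in\mathfrak l^\perp$ has $|X|\lesssim Q^{-3}$.

For $i$ high,
$$\exp(X)\,\omega_i=\omega_i+[X,\omega_i]+O\big(|X|\,|[X,\omega_i]|\big).$$
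Since $[X,\omega_i]\in\ft^\perp$, this first gives $|[X,\omega_i]|\lesssim Q^3\theta_i$. The error term is therefore $O(\theta_i)$. Hence $|X_\alpha|\lesssim\theta_i\,m_{\pm w\alpha}$ whenever $\alpha_i$ occurs in $\alpha$, the sign being chosen to make $\pm w\alpha$ positive. For each $\alpha\notin R_L$, take $i$ with $N_i=N_\alpha$. We obtain
\begin{equation}\label{eq:V}
|\mathcal V|\lesssim\prod_{\alpha\notin R_L}\frac{\Xi^2}{\tau N_\alpha}\ \prod_\alpha m_\alpha^2 .
\end{equation}

\emph{Step 4: conclusion.} For fixed $(a,b)$, part 3 of Lemma \ref{lem:packet} confines each of $t$ and $t'$ to a set of measure $O(\nu)$, where $\nu:=\prod_i\Xi/\tilde N_i$. Apply the Cauchy--Schwarz inequality in $t$ and in $t'$, and then on $\mathcal V\times G$. For fixed $a$, the variables $g$ and $g'$ are Haar distributed as functions of $b$. By \eqref{eq:bessel}, up to a negligible error the integral is
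$$\lesssim\nu\,|\mathcal V|\,(|I|\,|J|)^{1/2}\prod_iN_i\prod_\alpha N_\alpha^2 .$$
Now $\nu\prod_iN_i=\Xi^r(M\tau_0)^j\lesssim Q^{13r}$ and $\Xi^{2n}\le Q^{2r}$. Also $N_\alpha=M$ for $\alpha\in R_L$, and $N_\alpha\lesssim N$ for all $\alpha$. The lemma follows from \eqref{eq:m} and \eqref{eq:V}.
\end{proof}

\begin{prop}\label{prop:transfer}
For either value of $\tau$,
$$\|\Op(\psi_{\bh}\kappa)\|_{L^{p_1'}(G)\to L^{p_1}(G)}\lesssim N^\epsilon\,\big(|I|/|J|\big)^{1/2}\,\mathfrak D^{2/(r+1)} .$$
\end{prop}

\begin{proof}
Write $k=\psi_{\bh}\kappa$. Let $\phi$ be the product of the normalized characteristic function of $J_1$ and a smooth radial bump on $J_2$, obtained by dilating a fixed nonnegative bump with nonnegative Fourier transform. We normalize so that $\int_T\phi=1$. Then $\phi$ is $W_L$-invariant and $0\le\phi\lesssim1/|J|$. Set
$$H(\mu):=\sum_{w\in W_L}\hat\phi(\mu-w\mu).$$
Since $\mu-w\mu\in\fz^\perp$, only the second factor of $\phi$ enters. Thus $1\le H\le|W|$, the function $H$ is constant along $\fz$, and each of its derivatives gains a factor $\tau_0$. Hence $\beta':=\beta_0/H$ is admissible.

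A direct computation gives
$$\int_T\int_Tk(t-t')\,\phi(t')\,c_\mu(t)\,\overline{c_\mu(t')}\,dt\,dt'=H(\mu)\sum_{w\in W_L}\hat k(w\mu).$$
The coefficients $\hat k$ are negligible, and rapidly decreasing, outside the $Q^4$-neighbourhood of $S'$. On this neighbourhood $\beta_0=1$. If $\mu$ is dominant and $w\mu$ lies in it, then $w\mu$ is positive on all roots outside $R_L$, and so $w\in W_L$. Therefore \eqref{eq:gutz} and \eqref{eq:norm} yield
$$
\langle\Op(k)f,f'\rangle=\int_{G\times G}\int_J\int_Ik(t-t')\,\phi(t')\,\mathcal W_{\beta_0}f(a,b;t)\,\overline{\mathcal W_{\beta'}f'(a,b;t')}\,dt\,dt'\,da\,db,
$$
up to a negligible multiple of $\|f\|_1\|f'\|_1$.

Apply \eqref{eq:dec} for each $(a,b)$. The right hand side is then $\lesssim N^\epsilon|J|^{-1}\,\mathcal I_{p_1'}$, where
$$
\mathcal I_q:=\int_{G\times G}\|\mathcal W_{\beta_0}f(a,b;\cdot)\|_{L^q(I)}\,\|\mathcal W_{\beta'}f'(a,b;\cdot)\|_{L^q(J)}\,da\,db .
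$$
By \eqref{eq:bessel} and Lemma \ref{lem:overlap}, respectively,
$$
\mathcal I_2\lesssim(|I|\,|J|)^{1/2}\,\|f\|_2\|f'\|_2,\qquad
\mathcal I_1\lesssim(|I|\,|J|)^{1/2}\,\mathfrak D\,\|f\|_1\|f'\|_1 .
$$
The quantity $\mathcal I_q$ is the norm in $L^1(G\times G;L^q(I\times J))$ of $\mathcal W_{\beta_0}f(a,b;t)\,\mathcal W_{\beta'}f'(a,b;t')$, which is bilinear in $(f,f')$. We have $1/p_1'=1/2+1/(r+1)$. Bilinear complex interpolation \cite[Theorems 4.4.1 and 5.1.2]{bl} therefore gives
$$\mathcal I_{p_1'}\lesssim(|I|\,|J|)^{1/2}\,\mathfrak D^{2/(r+1)}\,\|f\|_{p_1'}\|f'\|_{p_1'},$$
and the proposition follows.
\end{proof}

\subsubsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We have to prove \eqref{eq:goal} under the conditions \eqref{eq:good}. Recall that $Q^{34}\le N$ and $n_L\ge j$.

\emph{The pointwise bound.} We have $\#S'\lesssim M^jN^{r-j}$, and each derivative of $\psi_{\bh}$ costs $O(Q^3)$. By \eqref{eq:kernel} and \eqref{eq:good}, the kernel of $\Op(\psi_{\bh}\kappa)$ is
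$$
\lesssim\#S'\prod_\alpha\frac{N_\alpha}{h_\alpha}
\lesssim N^{n+r}\,Q^{n+56r}\Big(\frac{Q^{17}}N\Big)^{j+n_L}
\le N^{n+r-2j}\,Q^{n+90r}.
$$
Multiplying by $|E|$, we see that \eqref{eq:goal} holds if $N^{r-2j}\le Q^{n/2-91r}$.

We may thus assume the opposite inequality. Then $x:=j/r$ is less than $1/2$. Since $x/(1-2x)\ge x+2x^2$ and $x+2x^2\le1$, we obtain
\begin{equation}\label{eq:gain}
N^j\ge Q^{\,n(x/2+x^2)-91r}.
\end{equation}

\emph{The choice of the radius.} Write $h_\alpha=Q^{-s_\alpha}$, and set
$$\Sigma:=\frac1n\sum_\alpha\min(s_\alpha,1).$$
We take $\tau=1/Q$ if $\Sigma\ge1/2$, and $\tau=1$ otherwise. By \eqref{eq:good}, in both cases
$$\tau^{-n}\prod_\alpha\max(1,\tau/h_\alpha)^2\le Q^{\,n+4(28r+n_L)} .$$
Consequently
\begin{equation}\label{eq:D}
\mathfrak D\lesssim N^n\,Q^{n+127r}\Big(\frac{Q^{34}}N\Big)^{n_L}\le N^{n-j}\,Q^{n+161r}.
\end{equation}

\emph{The ratio $|I|/|J|$.} The set $I$ is covered by $O(1)$ translates of a fixed multiple of $\mathcal B$, so $|I|\lesssim|\mathcal B|$. Among the sections of $\mathcal B_\tau$ parallel to $\fz$, the central one is the largest, and $\mathcal B_\tau$ has diameter $O(\tau)$. Hence $|J|\gtrsim|\mathcal B_\tau|\,(\tau_0/\tau)^j$.

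List the roots in increasing order of $h_\alpha$, and keep those that are not in the span of their predecessors. This gives a basis $\delta_1,\dots,\delta_r$ of $\ft$. Each root $\alpha$ is a combination of those $\delta_i$ with $h_{\delta_i}\le h_\alpha$. Therefore
$$|\mathcal B|\asymp\prod_ih_{\delta_i},\qquad|\mathcal B_\tau|\asymp\prod_i\min(h_{\delta_i},\tau).$$

Since $W$ acts irreducibly, $\sum_\alpha\alpha\otimes\alpha/|\alpha|^2=(n/r)\,\mathrm{Id}$. Taking the trace against an orthogonal projection, we see that a subspace of dimension $m$ contains at most $mn/r$ roots. So for every $u\ge0$,
$$\#\{\alpha:s_\alpha>u\}\le\frac nr\,\#\{i:s_{\delta_i}>u\}.$$
Integrating over $0\le u\le1$ gives $\sum_i\min(s_{\delta_i},1)\ge r\Sigma$.

If $\tau=1/Q$, it follows that $|\mathcal B|/|\mathcal B_\tau|\lesssim Q^{r(1-\Sigma)}\le Q^{r/2}$, while $(\tau/\tau_0)^j\le Q^{2j+2}$. If $\tau=1$, then $\mathcal B_\tau=\mathcal B$ and $(\tau/\tau_0)^j\le Q^{3j+2}$. As $j<r/2$, in both cases
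\begin{equation}\label{eq:IJ}
|I|/|J|\lesssim Q^{\,r/2+2j+2}.
\end{equation}

\emph{Conclusion.} By \eqref{eq:gain}, \eqref{eq:D} and the hypothesis on $E$,
$$|E|\,\mathfrak D\lesssim Q^{-n(1/2+x/2+x^2)+252r}.$$
By H\"older's inequality, the left hand side of \eqref{eq:goal} is at most $|E|^{2/(r+1)}$ times the norm in Proposition \ref{prop:transfer}. Use \eqref{eq:IJ}, together with $2n/(r+1)\ge r$ and $N^\epsilon\le Q$. We find that the left hand side is $O(Q^{\mathfrak e})$, where
$$
\mathfrak e=1+\Big(\frac r4+rx+1\Big)-r\Big(\frac12+\frac x2+x^2\Big)+504
=r\Big(\frac x2-x^2-\frac14\Big)+506 .
$$
Since $x/2-x^2\le1/16$ and $r\ge10^4$, we have $\mathfrak e\le-3r/16+506<-3$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Optimality was shown in \S\ref{sec:example}. For the upper bounds, let $\|\varphi\|_2=1$. By \eqref{eq:cardS},
$$\|\varphi\|_\infty^2\le\sum_{\mu\in S}\pi(\mu)^2\lesssim N^{d-2}.$$
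For $\ell>0$ set $E_\ell:=\{|\varphi|>\ell\}$. Put
$$q:=\frac{p_0-2}2=\frac2{n+r-2},\qquad n':=n-28r .$$
We claim that for every $\epsilon>0$ and all $\ell>0$,
\begin{equation}\label{eq:weak}
\ell^2\,|E_\ell|\lesssim N^\epsilon\,(\ell^2N^{-n})^{-q},
\end{equation}
and that the factor $N^\epsilon$ may be omitted when $\ell^2\gtrsim N^{d-2-n'/2}$.

\emph{High levels.} Let $f:=1_{E_\ell}\,\varphi/|\varphi|$. Then $\ell\,|E_\ell|\le\langle\varphi,f\rangle\le\|Pf\|_2$. With the splitting of Theorem \ref{thm:split},
$$\ell^2|E_\ell|^2\le\|P'\|_{L^2\to L^2}\,|E_\ell|+\|P''\|_{L^1\to L^\infty}\,|E_\ell|^2 .$$
Write $\ell^2=C_0N^{d-2}K^{-n'}$, where $C_0$ is a large constant. The set $E_\ell$ is empty if $K<1$. For $1\le K\le N$ the last term can be absorbed, and we get
$$\ell^2|E_\ell|\lesssim\log^n(2K)\,\big(KN^{-2}+K^3N^{-3}\big).$$
On the other hand, $d-2-n=n+r-2$, so
$$
(\ell^2N^{-n})^{-q}\asymp N^{-2}K^{2-\eta},\qquad\eta:=2-qn'=\frac{2(29r-2)}{n+r-2}<\frac12 .
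$$
Thus \eqref{eq:weak} holds for $K\le N^{1/(1+\eta)}$, and it holds with no loss for $K\le N^{1/2}$. At $K=N^{1/(1+\eta)}$,
$$\ell^2N^{-n}\asymp N^{(n+r-2)\frac{3\eta}{2(1+\eta)}}\le N^{87r}.$$

\emph{The remaining levels.} We may now assume that $\ell^2N^{-n}\lesssim N^{87r}$. Write $\ell^2=N^nQ^{3n/2}$. Then $Q\lesssim N^{116/r}$, so $Q\le N^{1/40}$. By Chebyshev's inequality, $|E_\ell|\le N^{-n}Q^{-3n/2}$. If $Q\ge N^\epsilon$, Theorem \ref{thm:small} gives
$$
\ell^2|E_\ell|\le\|1_{E_\ell}\varphi\|_2^2\le\|1_{E_\ell}P\,1_{E_\ell}\|_{L^2\to L^2}\lesssim N^\epsilon Q^{-3}=N^\epsilon(\ell^2N^{-n})^{-2/n}.
$$
This implies \eqref{eq:weak}, because $q\le2/n$. If $Q\le N^\epsilon$, the trivial bound $\ell^2|E_\ell|\le1$ gives \eqref{eq:weak} with $3\epsilon$ in place of $\epsilon$. The claim is proved.

\emph{Integration.} The claim says that $|E_\ell|\lesssim N^{nq+\epsilon}\ell^{-p_0}$. Integrating over $1\le\ell\lesssim N^{(d-2)/2}$, we obtain statement 2 for $p=p_0$, since $q/p_0=1/2-1/p_0$. H\"older's inequality extends it to $2\le p\le p_0$.

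Now let $p_0<p<\infty$, and note that $nq=(d-2)p_0/2-d$. In the integral $\int p\,\ell^{p-1}|E_\ell|\,d\ell$, the levels $\ell^2\gtrsim N^{d-2-n'/2}$ contribute
$$O\big(N^{nq+(d-2)(p-p_0)/2}\big)=O\big(N^{(d-2)p/2-d}\big).$$
The lower levels contribute at most the same quantity times $N^{\epsilon-n'(p-p_0)/4}$, and this factor is bounded if $\epsilon$ is small. This proves statement 1.
\end{proof}

\section{Proofs of the applications}

\subsection{Theorem \ref{thm:window}}

\begin{proof}
The eigenvalues of $\Delta$ lie in a fixed discrete subgroup of $\mathbb R$. So the interval $[\lambda^2,(\lambda+\delta)^2]$ contains $O(\lambda\delta)$ distinct eigenvalues. Write $P_{\lambda,\delta}f=\sum_m\varphi_m$ as a sum of the corresponding eigenfunctions. By Theorem \ref{thm:main} and the Cauchy--Schwarz inequality,
$$
\|P_{\lambda,\delta}f\|_p\lesssim\lambda^{\frac{d-2}2-\frac dp}\sum_m\|\varphi_m\|_2\lesssim\lambda^{\frac{d-2}2-\frac dp}\,(\lambda\delta)^{1/2}\,\|f\|_2 .\qedhere
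$$
\end{proof}

\subsection{Theorem \ref{thm:lower}}

\begin{proof}
Let $\|\varphi\|_2=1$ and $q<2$. Define $\vartheta\in(0,1)$ by $1/2=\vartheta/q+(1-\vartheta)/p_0$. By H\"older's inequality and Theorem \ref{thm:main},
$$1\le\|\varphi\|_q^\vartheta\,\|\varphi\|_{p_0}^{1-\vartheta}\lesssim\|\varphi\|_q^\vartheta\;\lambda^{n(1-\vartheta)\left(\frac12-\frac1{p_0}\right)+\epsilon}.$$
Since $(1-\vartheta)(1/2-1/p_0)=\vartheta\,(1/q-1/2)$, and $\vartheta$ is bounded below in terms of $G$, the estimate follows. It is optimal by \eqref{eq:beam}.
\end{proof}

\end{document}
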